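\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\m}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inv}{^{-1}}
\newcommand{\ob}{\mathbf o}
\newcommand{\tob}{\tilde{\mathbf o}}
\newcommand{\y}{\mathsf y}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{pro}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}

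\title[Trees, boundaries and $C^1$ actions]{Lattices in products of two trees act by $C^1$ diffeomorphisms on a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every torsion-free uniform lattice in a product of two thick trees acts faithfully by $C^1$ diffeomorphisms on $\m S^{11}\times\m S^{11}\times\m T^4$, with no invariant probability measure. This applies to the simple groups of Burger and Mozes, and to irreducible lattices in $\PGL_2\times\PGL_2$ over non-archimedean local fields of any characteristic. For these lattices of rank two, the principle of the Zimmer program that actions on closed manifolds come from linear representations therefore fails in class $C^1$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Margulis' superrigidity theorem describes the linear representations of an irreducible lattice of higher rank, and the Zimmer program asks for a similar description of its actions on closed manifolds \cite{Zim87,Fis11}. The guiding principle is that such actions should be accounted for by linear representations. The known differentiable examples bear this out, since they are obtained from homomorphisms to Lie groups by algebraic constructions and by surgeries such as those of Katok and Lewis \cite{KL96}. In low dimensions the principle was confirmed for real lattices by Brown, Fisher and Hurtado \cite{BFH22}, and in class $C^1$ by Brown, Damjanovi\'c and Zhang \cite{BDZ22}.

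The principle is most restrictive for lattices over non-archimedean local fields, which act on Euclidean buildings. Their real representations have relatively compact image, and finite image in positive characteristic \cite{Mar91,Ven88}. One thus expects their actions to be isometric, and finite in positive characteristic, whatever the dimension of the manifold. There are results in this direction for volume preserving actions \cite{FS08} and under bounds on the dimension \cite{GC26,PT26}. Gonen Cohen asks in \cite{GC26} whether a $p$-adic lattice can have a non-isometric $C^1$ action on a compact manifold of any dimension. To our knowledge, no such action of an irreducible non-archimedean lattice of rank at least two was known.

The natural source of non-isometric dynamics is the boundary. Derimay \cite{Der25} showed that the space of chambers at infinity of a regular thick Euclidean building is a Poisson boundary of its lattices, and deduced rigidity theorems for their morphisms and cocycles. This space is a Cantor set with no invariant probability measure. We show that for a product of two trees it can be placed, after multiplication by a torus, inside a $C^1$ action on a closed manifold. Below, $\overline T=T\cup\partial T$ is the end compactification of a tree $T$.

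\begin{theointro}\label{theo: main}
Let $T,T'$ be trees of bounded degree, and let $\Gamma<\Aut(T)\times\Aut(T')$ be discrete and torsion-free. Then $\Gamma$ acts faithfully by $C^1$ diffeomorphisms on
$$M=\m S^{11}\times\m S^{11}\times\m T^4.$$
There is a continuous equivariant surjection $\Pi:M\to\overline T\times\overline{T'}$, and:
\begin{enumerate}
\item on the open set $\Pi\inv(T\times T')$ the action is $C^\infty$, free and proper;
\item the set $\Pi\inv(\partial T\times\partial T')$ is homeomorphic to $\partial T\times\partial T'\times\m T^4$;
\item if $\Gamma$ is not amenable, it preserves no probability measure on $M$. In particular the action is not topologically conjugate to an isometric one.
\end{enumerate}
\end{theointro}

The manifold depends neither on the group nor on the trees. We have not tried to minimise its dimension. Applied to Bruhat-Tits trees, the theorem gives the following.

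\begin{corintro}\label{cor: arithmetic}
Let $G$ be a product of two adjoint simple algebraic groups of rank one over non-archimedean local fields, and let $\Gamma<G$ be an irreducible uniform lattice. Then $\Gamma$ acts faithfully by $C^1$ diffeomorphisms on a closed connected manifold, with no invariant probability measure. A subgroup of finite index acts in this way on $M$.
\end{corintro}

This covers the quaternionic lattices in $\PGL_2(\m Q_p)\times\PGL_2(\m Q_\ell)$, for which the question above has a positive answer. It also covers their analogues over function fields (see for instance \cite{SV17}), although every morphism from one of these to $\GL_n(\m R)$ has finite image. Outside the algebraic setting we obtain actions of lattices with no non-trivial linear representation at all.

\begin{corintro}\label{cor: BM}
All the finitely presented torsion-free simple lattices of Burger and Mozes \cite{BM00} embed in $\Diff^1(M)$.
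\end{corintro}

\begin{rem}
Our lattices have rank two, but their factors have rank one and they do not have property (T). We prove nothing about irreducible buildings of dimension at least two, and we do not contradict \cite[Conjecture 1]{GC26}, which excludes factors of rank one. The construction does not provide a H\"older continuous derivative. For rigidity of lattices in products acting on the circle in higher regularity, see \cite{Nav05}.
\end{rem}

The closest earlier construction is topological: Farrell and Lafont \cite{FL05} showed that torsion-free CAT(0) groups act faithfully by homeomorphisms on closed discs, and hence on spheres. The whole difficulty is to obtain a continuous derivative.

We start from a connected sum of spheres along $T$, as for Schottky groups or the trees of manifolds of \cite{Jak91}. This easily gives a Lipschitz action, even on $\m S^2$ (Proposition \ref{pro: Lipschitz}). It is not $C^1$, because an element of $\Gamma$ may permute the holes of arbitrarily small spheres. We therefore let the positions of the holes depend on a point of $\overline{T'}$ and a point of a torus, in such a way that a deep permutation is carried out over a very long time. This is related to the long thin covers of \cite{BLR08}, and to the conjugacies by which Navas \cite{Nav14} makes one-dimensional actions $C^1$-small.

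The main step is to extend the slow motion of the holes to their complement while keeping the relations of $\Gamma$ exact. For this the complement streams past the holes, driven by the Busemann cocycle of $T'$, so that successive permutations affect different layers. The shear between the layers is made small by shrinking its support, a device used for distortion in \cite{CF06}. Finally we do the same with $T$ and $T'$ exchanged, and each of the two spheres supplies the parameter needed by the other.\medskip

\noindent\textbf{Organisation of the paper.} Section \ref{sec: trees} constructs the slowly moving configurations of holes. In Section \ref{sec: blocks} we attach a sphere to each vertex and prove the main estimate. Section \ref{sec: charts} assembles these spheres into a $C^1$ manifold. Theorem \ref{theo: main} and its corollaries are proved in Section \ref{sec: actions}.

\section{Trees and configurations}\label{sec: trees}
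\subsection{Generalities about trees}
Let $T,T',\Gamma$ be as in Theorem \ref{theo: main}. After a barycentric subdivision, the vertices of each tree have a \emph{type} $0$ or $1$ which is preserved by $\Gamma$, and adjacent vertices have different types. Let $q$ be a bound for the degrees. Constants denoted by $C$, or implicit in $O(\cdot)$, depend only on $q$ and on some fixed cutoff functions. \emph{Smooth} means $C^\infty$.

A vertex $\ob=(o,a)$ of the square complex $T\times T'$ is called an \emph{observer}. Stabilizers of observers in $\Gamma$ are finite, hence trivial. The \emph{depth} of a vertex $v$ of $T$, as seen from $\ob$, is $d(o,v)$.

We regard a tree as a subset of the $\ell^1$ space on its vertices, each edge being a straight segment. For $p\in\overline{T'}$, a vertex $a$ and $k\in\m N$, the \emph{truncation} $p^a_k$ is the projection of $p$ to the closed ball $B(a,k)$. When $B(a,k)\subset B(\tilde a,l)$, the point $p^a_k$ is the image of $p^{\tilde a}_l$ under a linear map of norm at most $1$. The space $\overline{T'}$ is the inverse limit of the balls $B(a,k)$.

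The Busemann cocycle is $\beta_p(a,\tilde a)=d(a,p)-d(\tilde a,p)$, extended by continuity to $p\in\partial T'$. If $a$ and $\tilde a$ are adjacent, it is an affine function of $p^a_1$ with values in $[-1,1]$.

Fix a smooth $\psi:\m R\to[0,1]$, supported in $(-1,1)$, with $\sum_{k\in\m Z}\psi(s-k)=1$. For $s\ge0$ let
$$x(a,p,s)=\sum_{k\ge0}\psi(s-k)\,p^a_k.$$
This is a point of $T'$, which travels from $a$ towards $p$ as $s$ grows.

\begin{lem}\label{lem: level}
If $d(a,\tilde a)\le1$ and $s\ge3$, then $x(\tilde a,p,s-\beta_p(a,\tilde a))=x(a,p,s)$.
\end{lem}

\begin{proof}
Assume $a\ne\tilde a$. If $p$ is in the edge $[a,\tilde a]$, both sides equal $p$. Otherwise $\beta=\beta_p(a,\tilde a)$ is $\pm1$, and $p^{\tilde a}_{k-\beta}=p^a_k$ for all $k\ge1$.
\end{proof}

\subsection{Configurations}
Let $E_v$ be the set of edges at a vertex $v$ of $T$. As $\Gamma$ acts freely on the vertices of $T\times T'$, we can choose injections
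$$\kappa_{v,a}:E_v\to\{40,80,\ldots,40q\}$$
such that $\kappa_{\gamma v,\gamma a}(\gamma i)=\kappa_{v,a}(i)$ for all $\gamma\in\Gamma$. The group enters the construction only through these labellings.

A \emph{configuration} at $v$ is a family $\m c=(c_i)_{i\in E_v}$ of points of $\m R^{10}$. Write $\m R^{10}$ as a sum of five coordinate planes, numbered from $0$ to $4$. Let $x=(1-\tau)a_0+\tau a_1$ be a point of $T'$, where $a_0,a_1$ are adjacent and of types $0,1$. We let $\m k^l_v(x)$ be the configuration
$$i\mapsto\big((1-\tau)\kappa_{v,a_0}(i),\ \tau\kappa_{v,a_1}(i)\big)$$
in the plane number $l$. It is a linear function of $x$.

\begin{dfn}
A configuration is \emph{admissible} if it is a convex combination $\sum_{l=0}^4\lambda_l\m k^l_v(x_l)$ with $x_l\in T'$. It is \emph{fast} if $\lambda_0=1$, and \emph{slow} if $\lambda_0=0$.
\end{dfn}

The points of an admissible configuration have norm at most $40q$. Their mutual $\ell^1$ distances are at least $40$, so their Euclidean distances are greater than $12$. The segment from a fast configuration to a slow one consists of admissible configurations.

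\subsection{Slowly moving configurations}
Let $\m T^2=\m R^2/\m Z^2$ and $\varpi=(1,\sqrt2)$. For $n\ge1$ write
$$\epsilon_n=(\sqrt2-1)^n=m_n+m_n'\sqrt2,\qquad m_n,m_n'\in\m Z.$$
Then $|m_n|,|m_n'|\le\epsilon_n\inv$, and the character $\chi_n(y)=m_ny_1+m_n'y_2\in\m R/\m Z$ of $\m T^2$ satisfies $\chi_n(y-\beta\varpi)=\chi_n(y)-\epsilon_n\beta$ for every real $\beta$.

For $e\in\{0,1\}$, let $l(n,e)$ be $1+e$ if $n$ is odd and $3+e$ if $n$ is even. Define
$$\m c^n_v(a,p,y)=\sum_{e\in\{0,1\}}\ \sum_{\tau\in\chi_n(y)+\frac e2+\m Z}\psi(2\tau-3)\,\m k_v^{l(n,e)}\big(x(a,p,\tau/\epsilon_n)\big).$$
Only $\tau\in(1,2)$ contributes, so there is at most one term for each $e$, and the weights add up to $1$. We also set $\m c^0_v(a,p,y)=\m k^3_v(a)$.

For $j\in\m N$ define $\sigma_j\ge0$ by $(1+\sqrt2)^{\sigma_j}=\max(1,j/100)^{1/5}$, and with $n=\lfloor\sigma_j\rfloor$ let
$$\m c_{v,j}=(n+1-\sigma_j)\,\m c^n_v+(\sigma_j-n)\,\m c_v^{n+1}.$$
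Consecutive values of $n$ use different planes, so $\m c_{v,j}(a,p,y)$ is a slow admissible configuration.

\begin{lem}\label{lem: slow}\
\begin{enumerate}
\item For $j\le100$, the configuration $\m c_{v,j}(a,p,y)$ does not depend on $(p,y)$. For $j>100$ it is a linear function of $p^a_{\lfloor\sqrt j\rfloor}$ depending smoothly on $y$, and its first derivatives in these variables are $O(j)$.
\item If $d(a,\tilde a)\le1$, $|j-\tilde\jmath|\le1$, $j\ge1$ and $\beta=\beta_p(a,\tilde a)$, then
$$\big|\m c_{v,\tilde\jmath}(\tilde a,p,y-\beta\varpi)-\m c_{v,j}(a,p,y)\big|=O(j^{-1/5}).$$
\end{enumerate}
\end{lem}

\begin{proof}
For $j\le100$ we have $\sigma_j=0$. For $j>100$, the truncations which appear have radius at most $2/\epsilon_{n+1}+1\le6(j/100)^{1/5}\le\sqrt j$. Differentiating in $y$ costs at most a factor $C\epsilon_{n+1}^{-2}=O(j^{2/5})$. This gives (1).

For (2) we may assume that $j$ is large. Replacing $(a,y)$ by $(\tilde a,y-\beta\varpi)$ in $\m c^n_v$ replaces $\tau$ by $\tau-\epsilon_n\beta$. By Lemma \ref{lem: level} the point $x(a,p,\tau/\epsilon_n)$ is unchanged, and its weight changes by $O(\epsilon_n)=O(j^{-1/5})$. The same holds for $\m c_v^{n+1}$. Finally $|\sigma_{\tilde\jmath}-\sigma_j|=O(1/j)$.
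\end{proof}

For $p\in\overline{T'}$, let $Y_p$ be the set of maps $\y$ from the vertices of $T'$ to $\m T^2$ such that
\begin{equation}\label{eqn: torus}
\y(\tilde a)=\y(a)-\beta_p(a,\tilde a)\varpi\qquad\text{for all }a,\tilde a.
\end{equation}
Evaluation at any vertex is a bijection from $Y_p$ to $\m T^2$.

\section{Spheres with moving holes}\label{sec: blocks}
\subsection{The Lipschitz case}
We first treat a simpler problem, in order to show the shape of the construction. The result is not used later.

\begin{pro}\label{pro: Lipschitz}
The group $\Gamma$ acts on $\m S^2$ by bi-Lipschitz homeomorphisms, and this action is faithful if the action on $T$ is.
\end{pro}

\begin{proof}
For $k\le q$, let $P_k$ be the Riemann sphere with the $k$ parametrized discs $\zeta\mapsto5m+\zeta$, where $|\zeta|\le2$ and $1\le m\le k$. For each permutation of the discs, fix a diffeomorphism of $P_k$ which induces it and respects the parametrizations. For some small $r>0$, fix also diffeomorphisms $J_{k,m}$ of the sphere which have the form $\zeta\mapsto1/\zeta$ on the disc number $m$, and $\zeta\mapsto\mathrm{const}+r\zeta$ on the other discs.

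Let $v$ be a vertex of $T$ of degree $k$. For each vertex $a$ of $T'$ take a copy of $P_k$, whose discs are indexed by $E_v$ in the order given by $\kappa_{v,a}$. For each edge $[a_0,a_1]$, map the copy at $a_0$ to the copy at $a_1$ by the chosen diffeomorphism which respects the indexing. Since $T'$ is a tree, this identifies all the copies with one sphere $K_v$. Form the connected sum of the $K_v$ along $T$, by removing the discs $|\zeta|<1$ and gluing by $\zeta\mapsto1/\zeta$, and add $\partial T$. The group $\Gamma$ acts on the resulting set, and permutes the summands as it permutes the vertices.

An observer $(o,a)$ identifies this set with the Riemann sphere. We use the copies at $a$, leave $K_o$ as it is, and send a summand of depth $j\ge1$ into the appropriate hole by $\mathrm{const}+r^{j-1}J_{k,m}$. Consider two observers and a finite subtree containing both roots. On the corresponding finite connected sum, the two identifications differ by a diffeomorphism. On each summand it is one of finitely many maps, composed on both sides with similarities whose ratios have a product bounded above and below. These diffeomorphisms are thus uniformly bi-Lipschitz. As the subtree grows they converge uniformly to the change of identification, which is therefore bi-Lipschitz. An element $\gamma$ acts by the change from $(o,a)$ to $\gamma\inv(o,a)$.
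\end{proof}

To get a $C^1$ action, we will arrange that neighbouring observers see almost the same copy of $K_v$ when $v$ is deep. From now on we write points of $\m R^{11}$ as $z=(u,w)\in\m R\times\m R^{10}$, call $u$ the vertical coordinate, and identify $\m R^{10}$ with $\{u=0\}$. We let $\m S^{11}=\m R^{11}\cup\{\infty\}$.

\subsection{Vertical maps}
Let $f:\m R^{11}\to[0,1]$ be smooth, and constant outside a compact set.

\begin{lem}\label{lem: vertical}
For $L,\tilde L\ge1$ and $\beta\in\m R$, there is a unique map $U=U^f_{\tilde L,L,\beta}$ of $\m R^{11}$ which fixes the zeros of $f$, and sends any other point $(u,w)$ to a point $(\tilde u,w)$ such that $f>0$ between them and
\begin{equation}\label{eqn: vertical}
\tilde L(\tilde u+10)-L(u+10)+\int_u^{\tilde u}\Big(\frac1{f(s,w)}-1\Big)\mathrm ds=-\beta.
\end{equation}
It is a diffeomorphism, depending smoothly on $(\tilde L,L,\beta)$, and
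$$U^f_{L_3,L_2,\beta'}\circ U^f_{L_2,L_1,\beta}=U^f_{L_3,L_1,\beta+\beta'}.$$
If $|\beta|\le1$ and $|\tilde L-L|\le1$, then $U-\id$ is $O(L^{-1/2})$ in the $C^1$ norm, on any fixed region where $u$ is bounded.
\end{lem}

\begin{proof}
The left side of (\ref{eqn: vertical}) is strictly increasing in $\tilde u$, which gives uniqueness. Let $L_t=L+t(\tilde L-L)$, and consider the smooth time-dependent vertical vector field
$$\dot u=-\big(\beta+(\tilde L-L)(u+10)\big)\frac{f}{1+(L_t-1)f},\qquad0\le t\le1.$$
It vanishes where $f$ does. Along the other trajectories, $L_t(u_t+10)+\int_{u_0}^{u_t}(1/f-1)+\beta t$ is constant. So its time one map is $U$. The composition rule follows by adding two instances of (\ref{eqn: vertical}).

The function $f/(1+(L_t-1)f)$ is at most $1/L_t$, and its gradient is $\nabla f/(1+(L_t-1)f)^2$. Since $f\ge0$ has bounded second derivatives, $|\nabla f|\le C\sqrt f$, so this gradient is $O(L^{-1/2})$. The estimate follows.
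\end{proof}

Let $R=40q+7$. We use two functions: $f_0$ is compactly supported and equal to $1$ on $\{|u|\le8,\ |w|\le2R\}$, while $f_1$ vanishes for $|z|\le2$ and equals $1$ for $|z|\ge3$. The associated maps are written $U^0$ and $U^1$. Fix $L_0\ge10$ such that both move the points with $|u|\le8$ by less than $1/10$, whenever $L,\tilde L\ge L_0$, $|\tilde L-L|\le1$ and $|\beta|\le1$. For such parameters, $U^0$ is given on
$$Q=\{|u|\le7,\ |w|\le2R\}$$
by the affine rule
\begin{equation}\label{eqn: affine}
\tilde L(\tilde u+10)=L(u+10)-\beta.
\end{equation}
The map $U^1$ is given by the same rule for $3.1\le|z|\le4$, and is the identity for $|z|\le2$.

\subsection{Horizontal maps}
\begin{lem}\label{lem: horizontal}
For a fast configuration $\m b$ and a slow configuration $\m c$ at $v$, and for $0<\eta\le1$ and $u\in\m R$, there is a diffeomorphism $H=H_\eta(u;\m b,\m c)$ of $\m R^{10}$ supported in $B(0,2R)$, with the following properties.
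\begin{enumerate}
\item If $|u|\ge6$ then $H=\id$. If $|u|\le5$ then $H(b_i+w)=c_i+w$ for $|w|\le5$ and $i\in E_v$.
\item The maps $H^{\pm1}$ are smooth in $(\eta,u,\m b,\m c,w)$, and their derivatives of order $1$ to $3$ are at most $C\eta^{-C}$. They are unchanged when $\m b$ and $\m c$ are reindexed by the same bijection.
\item The vector field $W=(\partial_uH)\circ H\inv$ satisfies $\sup|\partial_{\m b}W|\le C\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda$ be a smooth function equal to $1$ on $[0,5]$ and to $0$ on $[6,\infty)$. Let $h_t$, $0\le t\le1$, be the flow of
$$X_t(w)=\sum_{i\in E_v}\lambda\big(|w-(1-t)b_i-tc_i|\big)\,(c_i-b_i).$$
The terms have disjoint supports, contained in the open ball $B(0,R)$. Thus $h_1(b_i+w)=c_i+w$ for $|w|\le5$. Fix a vector field $Z$ supported in $B(0,2R)$ and equal to $-w$ on $B(0,R)$. Its flow $D_\eta$ at time $\log(1/\eta)$ is the multiplication by $\eta$ on $B(0,R)$.

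Choose smooth functions $\theta_1,\theta_2:\m R\to[0,1]$ such that $\theta_2=1$ for $|u|\le5$, $\theta_2=0$ for $|u|\ge6$, and $\theta_1$ is supported in $\{5<|u|<6\}$ and equal to $1$ on the support of $\theta_2'$. Set
$$H=D_{\eta^{\theta_1(u)}}\circ h_{\theta_2(u)}.$$
Then (1) holds, and (2) follows from Gronwall's inequality since $Z$ flows for a time at most $\log(1/\eta)$. Moreover
$$W(w)=\theta_1'(u)\log(1/\eta)\,Z(w)+\theta_2'(u)\,\eta\,X_{\theta_2(u)}(w/\eta).$$
The first term does not depend on $\m b$, and $\partial_{\m b}X_t$ is bounded. This proves (3).
\end{proof}

\subsection{The differentiable case}
Fix a vertex $v$ of $T$, a point $p\in\overline{T'}$ and $\y\in Y_p$. To an observer $\ob=(o,a)$, with $j=d(o,v)$, we associate
$$L=L_0+j^{1/10},\qquad\eta=\frac1{\log(j+3)},\qquad\m c=\m c_{v,j}(a,p,\y(a)),$$
and the path of fast configurations $\m b(s)=\m k^0_v(x(a,p,s))$, whose derivative is bounded. Define a diffeomorphism of $\m R^{11}$ by
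$$\mc H_\ob(u,w)=\Big(u,\ H_\eta\big(u;\m b(L(u+10)),\m c\big)(w)\Big)$$
for $|u|\le7$, and by the identity elsewhere.

Say that two observers $\ob=(o,a)$ and $\tob=(\tilde o,\tilde a)$ are \emph{neighbours} if $d(o,\tilde o)\le1$ and $d(a,\tilde a)\le1$. Objects associated to $\tob$ carry a tilde. For neighbours, take $U^0$ and $U^1$ with parameters $\tilde L$, $L$ and $\beta=\beta_p(a,\tilde a)$, and let
$$G^0=\mc H_{\tob}\circ U^0\circ\mc H_\ob\inv.$$
On $Q$, the rule (\ref{eqn: affine}) and Lemma \ref{lem: level} show that both observers use the same fast configuration:
\begin{equation}\label{eqn: same}
\tilde{\m b}\big(\tilde L(\tilde u+10)\big)=\m b\big(L(u+10)\big).
\end{equation}
By Lemma \ref{lem: horizontal}(1), it follows that for $\zeta=(u,w)$ with $|\zeta|\le4$,
$$G^0(c_i+\zeta)=\tilde c_i+(\tilde u,w),$$
with $\tilde u$ given by (\ref{eqn: affine}). We may therefore define a diffeomorphism $G=G_{\tob,\ob}$ by
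$$G(c_i+\zeta)=\tilde c_i+U^1(\zeta)\quad\text{for }|\zeta|\le4,\ i\in E_v,\qquad G=G^0\quad\text{elsewhere}.$$
It is the identity outside a fixed compact set, so it extends to $\m S^{11}$.

\begin{pro}\label{pro: block}\
\begin{enumerate}
\item We have $G_{\tob,\ob}(c_i+\zeta)=\tilde c_i+\zeta$ for $|\zeta|\le2$.
\item If $\ob_1,\ob_2,\ob_3$ are pairwise neighbours, then $G_{\ob_3,\ob_2}\circ G_{\ob_2,\ob_1}=G_{\ob_3,\ob_1}$.
\item We have $\|G_{\tob,\ob}-\id\|_{C^1}\to0$ as $j\to\infty$, uniformly in all the other data.
\item The map $G_{\tob,\ob}$ depends on $(p,\y)$ only through $\y(a)$ and $p^a_{\ell}$, for some $\ell\le C(1+\sqrt j)$. If these two vary smoothly with a parameter, with derivatives at most $D$, then $G_{\tob,\ob}(z)$ is jointly smooth, and its derivative in the parameter is at most $C(j+1)^CD$.
\end{enumerate}
\end{pro}

\begin{proof}
The first point holds because $U^1$ is the identity for $|\zeta|\le2$.

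By Lemma \ref{lem: vertical} and the cocycle identity for $\beta$, the relation in (2) holds for the maps $G^0$ and for the maps $U^1$. A point within $3.5$ of some $c_i$ is sent within $3.6$ of the corresponding point of the next configuration, so all three maps are computed with $U^1$. Any other point is sent to a point at distance more than $3.4$ from the next configuration, so all three are computed with $G^0$. This proves (2).

We turn to (3). We have $|\tilde\eta-\eta|=O(1/j)$, and $|\tilde{\m c}-\m c|=O(j^{-1/5})$ by Lemma \ref{lem: slow} and (\ref{eqn: torus}). Lemma \ref{lem: vertical} then gives the claim on the balls $B(c_i,4)$, and also outside $Q$, where $G=U^0$. It remains to estimate $G^0$ on $Q$.

There $h=u-\tilde u$ is an affine function of $u$, and both $h$ and $h'$ are $O(1/L)$. By (\ref{eqn: same}), the horizontal component of $G^0$ is
$$H_{\tilde\eta}(u-h;\m b,\tilde{\m c})\circ H_\eta(u;\m b,\m c)\inv(w),\qquad\text{where }\m b=\m b(L(u+10)).$$
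Regard $\m b$ for a moment as an independent variable. By Taylor's formula and Lemma \ref{lem: horizontal}(2), this expression is $w-hW(w)+\mc E$, where $\mc E$ and its first derivatives in $(u,w,\m b)$ are at most
$$C\eta^{-C}\big(L^{-2}+|\tilde\eta-\eta|+|\tilde{\m c}-\m c|\big).$$
The term $hW$ and its derivatives in $(u,w)$ are at most $C\eta^{-C}/L$. By Lemma \ref{lem: horizontal}(3), its derivative in $\m b$ is at most $C\eta/L$. Substituting $\m b=\m b(L(u+10))$ multiplies the derivatives in $\m b$ by $O(L)$. Hence on $Q$,
$$\|G^0-\id\|_{C^1}\le C\eta+C\eta^{-C}\big(L\inv+Lj^{-1/5}\big).$$
This tends to $0$, since $\eta\sim1/\log j$ and $L\sim j^{1/10}$.

Finally, $(p,\y)$ enters only through $\beta$, the configurations $\m c$ and $\tilde{\m c}$, and the fast paths up to time $17(L+1)$. So (4) follows from the chain rule and Lemmas \ref{lem: slow}, \ref{lem: vertical} and \ref{lem: horizontal}.
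\end{proof}

\begin{dfn}
Let $K_v=K_v(p,\y)$ be the set of families $(z_\ob)$ of points of $\m S^{11}$, indexed by the observers, such that $z_{\tob}=G_{\tob,\ob}(z_\ob)$ for all neighbours $\ob,\tob$.
\end{dfn}

The complex $T\times T'$ is simply connected, so by Proposition \ref{pro: block}(2) each coordinate $z_\ob:K_v\to\m S^{11}$ is a bijection. Thus $K_v$ is a smooth sphere. By Proposition \ref{pro: block}(1) it contains, for each $i\in E_v$, a parametrized ball $\{|\zeta|\le2\}$, which every observer sees as $c_i+\zeta$.

\section{Trees of spheres}\label{sec: charts}
\subsection{Nesting the spheres}
Let $I$ be the M\"obius involution $I(u,w)=(-u,w)/|(u,w)|^2$ of $\m S^{11}$.

\begin{lem}\label{lem: eversion}
There are $r\in(0,1)$ and diffeomorphisms $J_{\m c,i}$ of $\m S^{11}$, defined for $\m c$ admissible and $i\in E_v$, such that for $|\zeta|\le2$ and $i'\ne i$,
$$J_{\m c,i}(c_i+\zeta)=I(\zeta),\qquad J_{\m c,i}(c_{i'}+\zeta)=I(c_{i'}-c_i)+r\zeta.$$
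They depend smoothly on $\m c$ and are unchanged by reindexing.
\end{lem}

\begin{proof}
For $e\in\m R^{10}$ with $10\le|e|\le100q$, let $h_e(\zeta)=I(I(e)+\zeta)-e$. This map fixes $0$. Its derivative there is $|e|^2$ times the half-turn in the plane spanned by $e$ and the vertical direction.

For $r$ small, we join the inclusion of $\overline B(0,2)$ to the map $\zeta\mapsto h_e(r\zeta)$ through embeddings into $B(0,3)$. First contract by $r|e|^2$, then rotate in that plane from $e$ towards the upward direction, and then follow $t\inv h_e(tr\zeta)$ for $0<t\le1$. This isotopy depends smoothly on $e$. By isotopy extension there are diffeomorphisms $k_e$, supported in $B(0,4)$ and smooth in $e$, with $k_e(\zeta)=h_e(r\zeta)$ for $|\zeta|\le2$.

To define $J_{\m c,i}$, apply $c_{i'}+\zeta\mapsto c_{i'}+k_{c_{i'}-c_i}(\zeta)$ near each $c_{i'}$ with $i'\ne i$, and then apply $z\mapsto I(z-c_i)$.
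\end{proof}

The \emph{block} of $v$ is $K_v$ with its balls $\{|\zeta|<1\}$ removed. For each edge of $T$, glue the blocks of its endpoints along the two corresponding unit spheres by $\zeta\mapsto I(\zeta)$. Add $\partial T$, and call the resulting set $\mc S(p,\y)$.

We define a surjection $\pi:\mc S(p,\y)\to\overline T$. Fix a smooth function $\rho:[1,2]\to[0,1/2]$, equal to $1/2$ near $1$ and to $0$ near $2$. In the block of $v$, on the collar $1\le|\zeta|\le2$ of an edge $[v,v']$, let
$$\pi=(1-\rho(|\zeta|))\,v+\rho(|\zeta|)\,v'.$$
Let $\pi=v$ on the rest of the block, and let $\pi$ be the identity on $\partial T$.

Let $\ob=(o,a)$ be an observer. We define by induction a map $\phi_\ob:\mc S(p,\y)\to\m S^{11}$ and, for each $v$ of depth $j\ge1$, a ball $B_v$ of centre $\xi_v$ and radius $r_v=r^{j-1}$. On the block of $o$ let $\phi_\ob=z_\ob$. Its holes are the balls of the children of $o$. If $v$ has depth $j\ge1$, configuration $\m c$, and edge $i$ towards $o$, let
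$$\phi_\ob=\xi_v+r_v\,J_{\m c,i}\circ z_\ob$$
on the block of $v$. By Lemma \ref{lem: eversion} this respects the gluing. The image is $B_v$ with the interiors of the balls of its children removed, the child $v'$ across the edge $i'$ having centre
\begin{equation}\label{eqn: centres}
\xi_{v'}=\xi_v+r_v\,I(c_{i'}-c_i).
\end{equation}
Send an end to the point common to the balls along the corresponding ray. Then $\phi_\ob$ is a bijection. Note that $\pi\circ\phi_\ob\inv$ is determined by the slow configurations seen from $\ob$.

\subsection{Coupling the two trees}
Carry out all the preceding constructions a second time with $T$ and $T'$ exchanged, and mark the results with a prime. Let $\mc M$ be the set of tuples $(t,p,\y,\y',\mathsf z,\mathsf z')$ with $t\in\overline T$, $p\in\overline{T'}$ and
$$\y\in Y_p,\quad\y'\in Y'_t,\quad\mathsf z\in\mc S(p,\y),\quad\mathsf z'\in\mc S'(t,\y'),\quad\pi(\mathsf z)=t,\quad\pi'(\mathsf z')=p.$$
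An observer $\ob=(o,a)$ defines a map
$$\Phi_\ob:\mc M\to M,\qquad\Phi_\ob=\big(\phi_\ob(\mathsf z),\ \phi'_\ob(\mathsf z'),\ \y(a),\ \y'(o)\big).$$
We write $t_n=t^o_n$ and $p_n=p^a_n$.

\begin{lem}\label{lem: bijection}
The map $\Phi_\ob$ is a bijection. Through it, $t_n$ and $p_n$ are smooth functions on $M$, with derivatives at most $Cr^{-2n}$.
\end{lem}

\begin{proof}
The truncation at radius $n$ of $\pi\circ\phi_\ob\inv(z)$ is a function of $z$ and of the configurations of the vertices of depth at most $n$. This function is smooth, because it is locally constant near the gluing spheres and near the balls of depth $n+1$. By Lemma \ref{lem: slow}(1), these configurations are constant if $n\le100$, and otherwise are smooth functions of $\y(a)$ and $p_{\lfloor\sqrt n\rfloor}$. The same holds with the trees exchanged.

Given $(z,z',y,y')\in M$, the equations
$$t=\pi\circ\phi_\ob\inv(z),\qquad p=\pi'\circ(\phi'_\ob)\inv(z'),\qquad\y(a)=y,\qquad\y'(o)=y'$$
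therefore determine $(t_n,p_n)$ by induction on $n$, as smooth functions on $M$. These truncations are compatible with one another, so the equations have exactly one solution. Hence $\Phi_\ob$ is bijective.

Let $d_n<\infty$ be the largest norm of the derivatives of $t_n$ and $p_n$. The configuration of a vertex of depth $l\ge1$ has derivative at most $Cl(1+d_{\lfloor\sqrt l\rfloor})$. On the block of a vertex $v\ne o$ of depth at most $n$, the point $t_n$ is a function, with uniformly bounded derivative, of $(z-\xi_v)/r_v$ and of the configuration at $v$. By (\ref{eqn: centres}),
$$d_n\le Cr^{-n}\Big(1+\sum_{100<l\le n}l\,r^l\,(1+d_{\lfloor\sqrt l\rfloor})\Big).$$
The series $\sum l\,r^{l-2\sqrt l}$ converges. So if $A\ge1$ and $d_k\le Ar^{-2k}$ for all $k<n$, then $d_n\le C'Ar^{-n}$, with $C'$ independent of $A$ and $n$. This is at most $Ar^{-2n}$ as soon as $C'r^n\le1$. Choosing $A$ to cover the finitely many other values of $n$ completes the induction.
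\end{proof}

\subsection{Changing the observer}
\begin{pro}\label{pro: C1}
For any two observers, $\Phi_{\tob}\circ\Phi_\ob\inv$ is a $C^1$ diffeomorphism of $M$. It is smooth on the open set where $t\in T$ and $p\in T'$.
\end{pro}

\begin{proof}
We may assume that the observers are neighbours. The inverse map is of the same kind, so it is enough to prove that the map is $C^1$. Its torus components are smooth by (\ref{eqn: torus}) and Lemma \ref{lem: bijection}. By symmetry we only have to study its first component $F:M\to\m S^{11}$. Depths are measured from $o$, and $z$ is the first coordinate on $M$.

For $n\ge2$, consider the connected sum of the $K_v$ of depth at most $n$, in which the balls of the edges leading to depth $n+1$ are not removed. It is a smooth sphere, the gluings being given by $I$. Both $\phi_\ob$ and $\phi_{\tob}$ define diffeomorphisms from it to $\m S^{11}$, if on the ball leading to a vertex $v$ of depth $n+1$ we use $\zeta\mapsto\xi_v+r_v\zeta$ and $\zeta\mapsto\tilde\xi_v+\tilde r_v\zeta$ respectively. At a point of $M$, take these two diffeomorphisms for the value of $(p,\y)$ at that point, and let $F_n$ be the image of $z$ under the change from the first to the second. The map $F_n:M\to\m S^{11}$ is smooth by Proposition \ref{pro: block}(4) and Lemma \ref{lem: bijection}.

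We have $F=F_n$ unless $z$ lies in a ball $B_v$ of depth $n+1$, in which case both take their value in $\tilde B_v$. So $F_n\to F$ uniformly, and $F$ is smooth where $t\in T$. It remains to show that the derivatives $DF_n$ form a uniformly Cauchy sequence.

Let $v$ have depth $j\ge2$. Both observers assign to it the same parent edge $i$, and the ratio $\lambda_v=\tilde r_v/r_v\in\{1,r,r\inv\}$ is the same for all its descendants. If $j\le n$, then on the block of $v$
\begin{equation}\label{eqn: transition}
F_n=\tilde\xi_v+\tilde r_v\,g_v\Big(\frac{z-\xi_v}{r_v}\Big),\qquad g_v=J_{\tilde{\m c},i}\circ G_{\tob,\ob}\circ J_{\m c,i}\inv.
\end{equation}
If $j=n+1$, the same formula holds on $B_v$ with the identity in place of $g_v$. Admissible configurations range over a compact set. So by Proposition \ref{pro: block}(3) and Lemma \ref{lem: slow}(2), there are $\delta_j\to0$ such that the derivative of $g_v$ is within $\delta_j$ of the identity on the unit ball.

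The objects $\m c$, $\tilde{\m c}$ and $g_v$ also depend on the point of $M$ through $(p,\y)$. By Lemma \ref{lem: slow}(1), Proposition \ref{pro: block}(4) and Lemma \ref{lem: bijection}, the derivative of this dependence is at most $Cj^Cr^{-C\sqrt j}$. In (\ref{eqn: centres}) and (\ref{eqn: transition}) it is multiplied by a radius, which gives a bound
$$\omega_j=Cj^Cr^{\,j-C\sqrt j},\qquad\text{with}\quad\sum_j\omega_j<\infty.$$
In particular $D\xi_v$ and $D\tilde\xi_v$ are uniformly bounded, and they change by $O(\omega_j)$ from $v$ to a child. Put
$$A_v=D\tilde\xi_v+\lambda_v(Dz-D\xi_v).$$
Differentiating (\ref{eqn: transition}) gives $DF_n=A_v+O(\delta_j+\omega_j)$ on the block of $v$ if $j\le n$, and $DF_n=A_v$ on $B_v$ if $j=n+1$.

Now let $m>n$. The maps $F_m$ and $F_n$ agree near any point whose coordinate $z$ is outside the balls of depth $n+1$. If $z$ lies in such a ball $B_v$, then $DF_n=A_v$, while $DF_m$ is given by the formulas above for $v$ or one of its descendants. Thus
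$$\sup_M|DF_m-DF_n|\le C\Big(\sup_{j>n}\delta_j+\sum_{j>n}\omega_j\Big),$$
which tends to $0$ as $n\to\infty$. Hence $F$ is $C^1$.
\end{proof}

\section{Actions of lattices}\label{sec: actions}
\subsection{Torsion-free groups}
\begin{proof}[Proof of Theorem \ref{theo: main}]
All our constructions use only the trees, their types and the labellings, and they do not depend on an ordering of the edges at a vertex. So for $\gamma\in\Gamma$, the map $G_{\gamma\tob,\gamma\ob}$ attached to $(\gamma v,\gamma p,\y\circ\gamma\inv)$ equals the map $G_{\tob,\ob}$ attached to $(v,p,\y)$. It follows that $\Gamma$ acts on $\mc M$, with $\Phi_{\gamma\ob}\circ\gamma=\Phi_\ob$.

Fix an observer $\ob$ and transport this action to $M$. The element $\gamma$ acts by
$$\Phi_\ob\circ\gamma\circ\Phi_\ob\inv=\Phi_{\gamma\inv\ob}\circ\Phi_\ob\inv,$$
which is a $C^1$ diffeomorphism by Proposition \ref{pro: C1}.

The map $\Pi=(t,p)$ is equivariant. It is surjective because $\pi$ and $\pi'$ are, and continuous because all its truncations are. As $\Gamma$ acts freely and properly on $T\times T'$, the action on $M$ is faithful, and (1) follows from Proposition \ref{pro: C1}. Each end has a single preimage under $\pi$ or $\pi'$. So $\Pi$ and the torus coordinates give a continuous bijection from the compact set $\Pi\inv(\partial T\times\partial T')$ to $\partial T\times\partial T'\times\m T^4$, which proves (2).

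An invariant probability measure on $M$ would give invariant probability measures on $\overline T$ and $\overline{T'}$. By the usual barycentre argument, $\Gamma$ would then preserve, in each tree, a finite set of vertices or a set of one or two ends. The stabilizer of such a set in the automorphism group of a locally finite tree is amenable. So $\Gamma$ would be a discrete subgroup of an amenable group, hence amenable. Since an isometric action on a compact metric space preserves a probability measure, (3) follows.
\end{proof}

Corollary \ref{cor: BM} is a special case, since these groups are torsion-free uniform lattices in products of two regular trees \cite{BM00}.

\subsection{Algebraic groups}
\begin{proof}[Proof of Corollary \ref{cor: arithmetic}]
Each factor of $G$ acts faithfully, properly and cocompactly on its Bruhat-Tits tree. So $\Gamma$ is a non-amenable discrete subgroup of $\Aut(T)\times\Aut(T')$, acting cocompactly on $T\times T'$. It is finitely generated and contained in a product of two linear groups, hence residually finite. It has finitely many conjugacy classes of finite subgroups, since each of them fixes a point. It therefore has a torsion-free subgroup $\Gamma_0$ of some finite index $n$, and Theorem \ref{theo: main} applies to $\Gamma_0$.

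The set of $\Gamma_0$-equivariant maps $\Gamma\to M$ is a manifold diffeomorphic to $M^n$, on which $\Gamma$ acts by $C^1$ diffeomorphisms through right translation. Evaluation at the identity is a $\Gamma_0$-equivariant surjection onto $M$. So there is no invariant probability measure, and $\Gamma_0$ acts faithfully. An element outside $\Gamma_0$ permutes the $n$ factors non-trivially, so $\Gamma$ acts faithfully too.
\end{proof}

\begin{rem}
Uniformity is necessary in Corollary \ref{cor: arithmetic}. An irreducible non-uniform lattice in $G$ exists only in some characteristic $\ell>0$, and it contains $(\m Z/\ell\m Z)^n$ for every $n$. By the theorem of Mann and Su \cite{MS63} it cannot act faithfully by homeomorphisms on a closed connected manifold. By the normal subgroup theorem \cite{Mar91}, all its actions on such manifolds have finite image.
\end{rem}

\begin{thebibliography}{BFH22}
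\bibitem[BLR08]{BLR08} A.~Bartels, W.~L\"uck and H.~Reich, \emph{Equivariant covers for hyperbolic groups}, Geom. Topol. 12 (2008).
\bibitem[BDZ22]{BDZ22} A.~Brown, D.~Damjanovi\'c and Z.~Zhang, \emph{$C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. 158 (2022).
\bibitem[BFH22]{BFH22} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).
\bibitem[BM00]{BM00} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).
\bibitem[CF06]{CF06} D.~Calegari and M.~Freedman, \emph{Distortion in transformation groups}, Geom. Topol. 10 (2006).
\bibitem[Der25]{Der25} A.~Derimay, \emph{Poisson boundaries of building lattices and rigidity with hyperbolic-like targets}, arXiv:2505.02855.
\bibitem[FL05]{FL05} F.~T.~Farrell and J.-F.~Lafont, \emph{EZ-structures and topological applications}, Comment. Math. Helv. 80 (2005).
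\bibitem[Fis11]{Fis11} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011.
\bibitem[FS08]{FS08} D.~Fisher and L.~Silberman, \emph{Groups not acting on manifolds}, Int. Math. Res. Not. (2008), arXiv:0801.0875.
\bibitem[GC26]{GC26} S.~Gonen Cohen, \emph{Actions of lattices in $p$-adic and $S$-arithmetic groups on manifolds}, arXiv:2607.00697.
\bibitem[Jak91]{Jak91} W.~Jakobsche, \emph{Homogeneous cohomology manifolds which are inverse limits}, Fund. Math. 137 (1991).
\bibitem[KL96]{KL96} A.~Katok and J.~Lewis, \emph{Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. 93 (1996).
\bibitem[MS63]{MS63} L.~N.~Mann and J.~C.~Su, \emph{Actions of elementary $p$-groups on manifolds}, Trans. Amer. Math. Soc. 106 (1963).
\bibitem[Mar91]{Mar91} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
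\bibitem[Nav05]{Nav05} A.~Navas, \emph{Quelques nouveaux ph\'enom\`enes de rigidit\'e pour les groupes de diff\'eomorphismes du cercle}, Comment. Math. Helv. 80 (2005).
\bibitem[Nav14]{Nav14} A.~Navas, \emph{Sur les rapprochements par conjugaison en dimension $1$ et classe $C^1$}, Compos. Math. 150 (2014).
\bibitem[PT26]{PT26} \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.
\bibitem[SV17]{SV17} J.~Stix and A.~Vdovina, \emph{Simply transitive quaternionic lattices of rank $2$ over $\m F_q(t)$ and a non-classical fake quadric}, Math. Proc. Cambridge Philos. Soc. 163 (2017).
\bibitem[Ven88]{Ven88} T.~N.~Venkataramana, \emph{On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. 92 (1988).
\bibitem[Zim87]{Zim87} R.~J.~Zimmer, \emph{Actions of semisimple groups and discrete subgroups}, Proceedings of the ICM (Berkeley, 1986), Amer. Math. Soc., 1987.
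\end{thebibliography}
\end{document}
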